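\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness of B\"ohm's Einstein metrics]{Uniqueness and nondegeneracy of B\"ohm's Einstein metrics on spheres and products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $SO(p+1)\times SO(q+1)$-invariant Einstein metrics on $S^{p+q+1}$ and $S^{p+1}\times S^q$ in the range $p,q\ge2$, $p+q\le8$, where B\"ohm found infinitely many of them. We classify these metrics: there is exactly one for each number of totally umbilic principal orbits. We also show that none of them has a nontrivial invariant infinitesimal Einstein deformation, and that all those on $S^{p+1}\times S^q$ have a reflection symmetry.
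\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Einstein equation $\Ric(g)=ng$ for metrics
\begin{equation}\label{eq:metric}
g=dt^2+f(t)^2g_{S^p}+h(t)^2g_{S^q},\qquad 0<t<\ell,
\end{equation}
where $g_{S^p}$, $g_{S^q}$ are the unit round metrics and
\begin{equation}\label{eq:range}
p,q\ge2,\qquad n=p+q\le8.
\end{equation}
Up to an equivariant diffeomorphism, every metric on $S^{n+1}$ or $S^{p+1}\times S^q$ which is invariant under the standard action of $SO(p+1)\times SO(q+1)$ has this form. Put
$$
A=\frac{p-1}{f^2},\qquad B=\frac{q-1}{h^2},\qquad H=p\frac{f'}f+q\frac{h'}h .
$$
Then the equation reads
\begin{equation}\label{eq:Einstein}
\left\{\begin{aligned}
(f'/f)'+Hf'/f&=A-n,\\
(h'/h)'+Hh'/h&=B-n,\\
H'+p(f'/f)^2+q(h'/h)^2&=-n.
\end{aligned}\right.
\end{equation}

Homogeneous Einstein metrics on spheres were classified by Ziller \cite{Ziller}. The first inhomogeneous ones are due to B\"ohm \cite{Bohm}, who showed in 1998 that under \eqref{eq:range} both manifolds carry infinitely many Einstein metrics of the form \eqref{eq:metric}. This covers the spheres $S^5,\dots,S^9$. Gibbons--Hartnoll--Pope \cite{GHP} computed the first of these metrics numerically and arranged them in one sequence $\mathrm{Bohm}(p,q)_k$, alternating between the two manifolds. For their instability, see \cite{GHP} and Verger \cite{Verger}.

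B\"ohm's work has been followed by many existence theorems. Foscolo--Haskins \cite{FH} and Chi \cite{Chi} found Einstein metrics on $S^6$ and $S^8$ with other symmetry groups. For the ansatz \eqref{eq:metric} beyond the range \eqref{eq:range}, see Nienhaus--Wink \cite{NW} for $S^{10}$, Buttsworth--Hodgkinson \cite{BH} for $S^{12}$, Wang \cite{Wang} for $S^{11}$, $S^{12}$, $S^{13}$ and $S^3\times S^7$, and Huang \cite{Huang} for $S^3\times S^7$.

These arguments bound the number of solutions from below. They do not tell whether the sequence seen numerically is complete, or whether its members are nondegenerate. To our knowledge, both questions have remained open for every pair in \eqref{eq:range}, including $p=q=2$, which gives $S^5$ and $S^3\times S^2$. We answer them here in the whole range \eqref{eq:range}.

\section{Main results}

\subsection{Uniqueness}
We first recall the boundary conditions. On both manifolds we have
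\begin{equation}\label{eq:initial}
(f,f',h,h')(0)=(0,1,a,0)
\end{equation}
with some $a>0$. At the other end, with some $\tilde a>0$,
\begin{equation}\label{eq:final}
(f,f',h,h')(\ell)=
\begin{cases}
(\tilde a,0,0,-1)&\text{on }S^{n+1},\\
(0,-1,\tilde a,0)&\text{on }S^{p+1}\times S^q.
\end{cases}
\end{equation}
We use two results of B\"ohm.
\begin{itemize}
\item[(B1)] \cite[Theorem 2.3]{Bohm} For each $a>0$, the problem \eqref{eq:Einstein}, \eqref{eq:initial} has a unique local solution, and this solution defines a smooth Einstein metric near the singular orbit.
\item[(B2)] \cite[Theorems 3.4 and 3.6]{Bohm} Under \eqref{eq:range}, each of the two boundary value problems \eqref{eq:Einstein}, \eqref{eq:initial}, \eqref{eq:final} has infinitely many solutions.
\end{itemize}

The \emph{nodal number} of a solution is the number of critical points of $f/h$ in $(0,\ell)$. Equivalently, it is the number of totally umbilic principal orbits. Our first result says that this number determines the metric.

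\begin{theorem}[Classification of invariant Einstein metrics]\label{thm:main}
Assume \eqref{eq:range}. Consider the $SO(p+1)\times SO(q+1)$-invariant metrics with $\Ric(g)=ng$ on $S^{n+1}$ and on $S^{p+1}\times S^q$, up to equivariant isometry. For every integer $k\ge0$ there is exactly one such metric $g_k$ with nodal number $k$, and there are no others. The metric $g_k$ lives on $S^{n+1}$ if $k$ is even and on $S^{p+1}\times S^q$ if $k$ is odd.
\end{theorem}

Here $g_0$ is the round metric and $g_1$ is the Einstein product of round metrics. By Bochner's theorem an invariant Einstein metric on these manifolds has positive Einstein constant. Hence Theorem \ref{thm:main} lists all of them up to scaling. The existence part is essentially B\"ohm's; the new part is the uniqueness.

\subsection{Symmetry and nondegeneracy}
Our second result describes the metrics $g_k$. We write $a_k$ for the value of $a$ in \eqref{eq:initial} which corresponds to $g_k$.

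\begin{theorem}[Properties of the metrics $g_k$]\label{thm:properties}
Assume \eqref{eq:range}.
\begin{itemize}
\item[(i)] \emph{(Symmetry).} If $k$ is odd, then $f(\ell-t)=f(t)$ and $h(\ell-t)=h(t)$. If $k$ is even and $p=q$, then $f(\ell-t)=h(t)$.
\item[(ii)] \emph{(Ordering).} We have $a_{k+2}<a_k$ for all $k\ge0$.
\item[(iii)] \emph{(Nondegeneracy).} Every smooth invariant solution of the linearization of $\Ric(g)=ng$ at $g_k$ is a Lie derivative of $g_k$.
\end{itemize}
\end{theorem}

The proof goes as follows. We shoot from each singular orbit to the principal orbit with $H=0$. This produces two spirals in a plane, whose intersections are the Einstein metrics. This matching procedure is the one used in \cite{FH,NW}, and our coordinates are a variant of those in \cite{Chi,NW}. We then show that each spiral is a graph over an energy variable, and that all intersections are transversal and have the same sign.

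To this end we differentiate with respect to the shooting parameter and follow the signs of two Wronskian-type quantities $P$ and $Q$. This strategy comes from the uniqueness theory for radial solutions of semilinear elliptic equations; see Coffman \cite{Coffman} and Kwong \cite{Kwong} for positive solutions and Tang \cite{Tang} for nodal ones. The main difficulty appears when $p\ne q$. In that case the coefficient coupling $Q$ to $P$ is unbounded from below near the centre of the spirals, so the region $\{P>0,\ Q>0\}$ is not invariant. We construct a smaller, explicit region which is invariant.

\medskip
\noindent\textbf{Organization of the paper.} In Section \ref{sec:reduction} we reduce \eqref{eq:Einstein} to a polynomial system. Section \ref{sec:mono} contains the sign estimates for $P$ and $Q$. The two theorems are proved in Section \ref{sec:class}. Section \ref{sec:ext} gives an extension and explains the restriction on $n$.

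\medskip
\noindent\textbf{Notations.} We assume \eqref{eq:range} throughout, with no order imposed on $p$ and $q$. We write $z_+=\max\{z,0\}$ and
$$
M=n-1,\qquad m=\sqrt{M/2},\qquad x_0=\sqrt{q/p},\qquad \delta=\frac{2(q-p)}{m\sqrt{pq}} .
$$

\section{Reduction to a polynomial system}\label{sec:reduction}

\subsection{Change of variables}
Let $w=f'/f-h'/h$, $S=pA+qB$ and $L=(H^2+n^2)^{1/2}$. Define
\begin{equation}\label{eq:variables}
x=\sqrt{pq}\,\frac wL,\qquad y=m\sqrt{pq}\,\frac{A-B}S,\qquad \gamma=\frac HL,\qquad \beta=m\gamma .
\end{equation}
We will use the abbreviations
\begin{gather*}
\alpha=\gamma^2,\qquad \eps=1-\alpha,\qquad D=y-\beta x,\qquad K=K(x)=1-\frac{x^2}M,\\
R=R(y)=\Big(1+\frac{x_0y}m\Big)\Big(1-\frac y{mx_0}\Big)=1+\frac\delta2y-\frac2My^2 .
\end{gather*}
Let $\Omega=(-\sqrt M,\sqrt M)\times(-m/x_0,mx_0)$ be the rectangle where $K,R>0$. A dot denotes the derivative with respect to the time $s$ given by $ds=(2mL/n)\,dt$.

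\begin{lemma}[Reduced system]\label{lem:system}
Solutions of \eqref{eq:Einstein} with $f,h>0$ correspond, up to translation in $t$, to trajectories in $\Omega\times(-m,m)$ of
\begin{equation}\label{eq:system}
\dot x=KD,\qquad \dot y=-xR,\qquad \dot\beta=-\frac\eps2(1+x^2).
\end{equation}
The point $(x,y,\beta)$ determines $(f,f',h,h')$. Each maximal trajectory meets $\{\beta=0\}$ exactly once.
\end{lemma}

\begin{proof}
We have $p(f'/f)^2+q(h'/h)^2=(H^2+pqw^2)/n$. Hence \eqref{eq:Einstein} is equivalent to
\begin{equation}\label{eq:three}
H'=-\frac{L^2}n(1+x^2),\qquad nS=(M-x^2)L^2,\qquad w'=-Hw+A-B.
\end{equation}
Since $L'=\gamma H'$, we obtain the equations for $x$ and $\beta$. The two factors of $R$ equal $nA/S$ and $nB/S$, and
$$
(A-B)'S-(A-B)S'=-2nABw .
$$
This gives the equation for $y$.

Conversely, $\beta$ determines $L=n/\sqrt\eps$ and $H$. Then $x$ determines $w$ and $S$, and finally $y$ determines $A$ and $B$. The box $\Omega\times(-m,m)$ is invariant because its faces are. The last assertion follows from the equation for $\beta$.
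\end{proof}

The axis $x=y=0$ is a trajectory. It represents the singular suspension of the Einstein product $S^p\times S^q$. Along any other trajectory we have $(x,y)\ne(0,0)$.

For later use we record some bounds. We have $\delta=0$ if $p=q$, and otherwise
$$
\begin{array}{c|cccccc}
\{p,q\}&\{2,3\}&\{2,4\}&\{2,5\}&\{3,4\}&\{2,6\}&\{3,5\}\\ \hline
\delta^2&1/3&4/5&6/5&1/9&32/21&32/105
\end{array}
$$
The function $R$ is concave, with $R(0)=1$ and maximum $1+(q-p)^2/(4pq)$, and both its zeros have modulus at least $1$. Therefore
\begin{equation}\label{eq:bounds}
m^2\le\frac72,\qquad |\delta|\le\min\Big\{\frac23m,\ \frac78\sqrt2\Big\},\qquad 1-|y|\le R\le\frac43\quad\text{in }\Omega .
\end{equation}

\subsection{Behavior at the singular orbit}
We call the trajectory given by (B1) the \emph{regular trajectory} with parameter $a$. We regard $x,y$ as functions of $(\beta,a)$ along it, and put
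$$
u=\frac{\partial_ax}{K},\qquad v=\frac{\partial_ay}{R},
$$
the derivatives being taken at fixed $\beta$. Let $K_0=K(x_0)>0$ and $\nu=(1+x_0^2)/m$.

\begin{lemma}[Smooth dependence]\label{lem:start}
The functions $x,y$ are smooth on $(-m,m]\times(0,\infty)$. As $\beta\to m$ we have
$$
(x,y)\to(x_0,mx_0),\qquad \dot\eps/\eps\to\nu,\qquad u=O(\eps),\qquad D=O(\eps).
$$
Moreover, $v$ extends smoothly to $\beta=m$, with a positive value there.
\end{lemma}

\begin{proof}
By \eqref{eq:initial}, as $t\to0$ we have $s\to-\infty$ and $(x,y,\beta)\to(x_0,mx_0,m)$, and
$$
\rho:=\frac R\eps=\frac{ABL^2}{S^2}\to\frac{q-1}{(p-1)a^2}.
$$
The limit point is an equilibrium of \eqref{eq:system}. The linearization there is triangular, with eigenvalues $-mK_0,\nu,\nu$, and the stable direction is the $x$-axis. So the trajectory lies on the unstable manifold, which is locally a smooth graph over $(y,\beta)$.

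We use $(R,\eps)$ as local coordinates on this graph. Then $\dot R=\nu_1R$ and $\dot\eps=\nu_2\eps$, where $\nu_1=-x\,dR/dy$ and $\nu_2=\gamma(1+x^2)/m$ are smooth functions of $(R,\eps)$, both equal to $\nu$ at the origin. Thus
$$
\frac{d\rho}{d\eps}=\frac\rho\eps\Big(\frac{\nu_1}{\nu_2}(\rho\eps,\eps)-1\Big),
$$
and the right side is smooth up to $\eps=0$. Hence $\rho,x,y$ are smooth in $(\eps,a)$ up to $\eps=0$. For other values of $\beta$, smoothness follows from \eqref{eq:system}. At $\eps=0$ we have $x=x_0$ and $D=0$ for every $a$. Finally,
$$
v=\frac{\partial_a\log\rho}{dR/dy},
$$
and at $\eps=0$ the numerator and the denominator are both negative.
\end{proof}

\section{Monotonicity of the shooting curve}\label{sec:mono}

\subsection{Wronskian identities}
For $0\le\beta<m$ and $(x,y)\ne(0,0)$ let
$$
\Delta=1-\frac{\beta^2}4,\qquad W=x^2-\beta xy+y^2=x^2+yD,\qquad T=\frac{xy}W .
$$
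Since $M\le7$, we have
\begin{equation}\label{eq:Delta}
\Delta=\frac{8-M+M\eps}8\ge\frac{1+7\eps}8\ge\eps .
\end{equation}
In particular $W$ is positive definite, and $W\ge\Delta x^2$. Along a regular trajectory we define
\begin{equation}\label{eq:PQ}
P=xu+Dv,\qquad Q=xv+\frac{xv-yu}W .
\end{equation}
The goal of this section is the following statement.

\begin{proposition}[Positivity]\label{prop:positive}
For every $a>0$ we have $P>0$ and $Q>0$ as long as $\beta\ge0$.
\end{proposition}

We begin with the equations for $P$ and $Q$.

\begin{lemma}[Equations for $P$ and $Q$]\label{lem:PQ}
We have
\begin{equation}\label{eq:PQdot}
\dot P=\Big(\frac\eps2T-\beta K\Big)P+\frac\eps2x^2Q,\qquad \dot Q=\Sigma P-\frac\eps2TQ,
\end{equation}
where
\begin{equation}\label{eq:Sigma}
\Sigma=K+\frac\eps2T^2+\frac{(x^2-2y^2)(x^2-y^2)}{MW^2}+\frac{\delta y(x^2-y^2)}{2W^2}.
\end{equation}
\end{lemma}

\begin{proof}
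We take $\beta$ as the independent variable in \eqref{eq:system}, differentiate in $a$, and return to the time $s$. This gives
$$
\dot u=Rv-\beta Ku-\frac{2xD}{1+x^2}Ku,\qquad \dot v=-\frac{1-x^2}{1+x^2}Ku .
$$
The zeros of $x$ are simple, so by continuity we may work where $x\ne0$. Let $V=(1+x^2)v/x$. Using $\dot D=-xR-\beta KD+\frac\eps2x(1+x^2)$, we find
\begin{equation}\label{eq:PV}
\dot P=-\beta KP+\frac\eps2x^2V,\qquad \dot V=K\Big(1-\frac1{x^2}\Big)P .
\end{equation}
Next,
\begin{equation}\label{eq:Wdot}
\dot W=-\beta KW-(R-K)x(2y-\beta x)+\frac\eps2(1+x^2)xy,
\end{equation}
and the derivative of $y/x$ is $-KW/x^2-(R-K)$. Therefore $Z=y/(xW)$ satisfies
$$
\dot Z=-\frac K{x^2}+\beta KZ+(R-K)\frac{y^2-x^2}{W^2}-\frac\eps2(1+x^2)\frac{y^2}{W^2}.
$$
We have $V=Q+ZP$, $x^2Z=T$ and $R-K=\frac\delta2y+(x^2-2y^2)/M$. Inserting these in \eqref{eq:PV} yields \eqref{eq:PQdot}.
\end{proof}

\subsection{A barrier}
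If $\delta\ne0$, the last term in \eqref{eq:Sigma} changes sign and is homogeneous of degree $-1$ in $(x,y)$. To compensate for it we will prove the lower bound $Q/P>\beta/(\eps N)$, which has the same degree. Here
$$
N=\max\{|x|,\sqrt J\},\qquad J=\frac{x^2+W}2=x^2+\frac{yD}2 .
$$
By \eqref{eq:PQdot}, the quotient $\chi=Q/P$ solves
$$
\dot\chi=\Sigma+(\beta K-\eps T)\chi-\frac\eps2x^2\chi^2 .
$$
The derivative of $\beta/\eps$ is $-(1+\alpha)(1+x^2)/(2\eps)$. Thus, at any point where $\chi=\beta/(\eps N)$,
\begin{equation}\label{eq:touch}
2\eps N\,\frac d{ds}\Big(\chi-\frac\beta{\eps N}\Big)=F,
\end{equation}
where
\begin{equation}\label{eq:F}
\begin{aligned}
F&=(1+\alpha)(1+x^2)+G-2\beta\eps T-\frac{\beta^2x^2}N+2\eps N\Sigma,\\
G&=2\beta\big(\beta K+\dot N/N\big).
\end{aligned}
\end{equation}
Here $\dot N$ is computed from \eqref{eq:system}, so $F$ is an explicit function of $(x,y,\beta)$. Where $yD=0$ the two expressions for $N$ agree, and we allow the derivative of either one.

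\begin{lemma}[Barrier inequality]\label{lem:barrier}
Let $4\le M\le7$. Then $F>0$ for all $(x,y)\in\Omega\setminus\{0\}$ and $0\le\beta<m$.
\end{lemma}

\begin{proof}
The function $F$ is unchanged under $(x,y,\delta)\mapsto(-x,-y,-\delta)$, which amounts to exchanging $p$ and $q$. So we assume $0\le x<\sqrt M$. With $b=|x^2-y^2|/W$, we will use
\begin{equation}\label{eq:b}
b^2=1+2\beta T-4\Delta T^2,\qquad (x^2-2y^2)(x^2-y^2)\ge-\frac{x^4}8 .
\end{equation}

\medskip
\noindent\textbf{Step 1: The sector $0\le y\le\beta x$.}
Here $N=x>0$ and $G=2\beta Ky/x$. Let $r=\Delta T\ge0$. Since $W\ge\Delta x^2$, we have $y/x\ge r$, and so
\begin{equation}\label{eq:A1}
G-2\beta\eps T\ge mr\phi-\frac{\gamma r}mx^2,\qquad \phi:=2\gamma\Big(1-\frac\eps\Delta\Big)\ge0 .
\end{equation}

The identity in \eqref{eq:b} says that $\sqrt\Delta\,b=\sin\psi$ and $r=\beta/4+\frac12\cos\psi$ for some $\psi\in[0,\pi]$. Hence
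$$
r\le\frac{2+\beta}4<1,\qquad r\sqrt\Delta\,b\le r_1:=\min\Big\{r,\frac{1+\beta}4\Big\}.
$$
By \eqref{eq:Delta}, $\eps\Delta^{-3/2}\le\eps\,((1+7\eps)/8)^{-3/2}$. The right side is largest at $\eps=2/7$, where it is less than $5/4$. With \eqref{eq:bounds} we get $|\delta|\eps Tb\le\frac56mr_1$.

The equality in \eqref{eq:Delta} also gives $\Delta^2\ge M(8-M)\eps/16$, so that
$$
\frac{\eps}{4M\Delta^2}\le\frac4{M^2(8-M)}<\frac1{12}.
$$
Inserting these estimates and \eqref{eq:A1} in \eqref{eq:F}, we obtain
\begin{equation}\label{eq:A2}
\begin{aligned}
F\ge{}&(1+\alpha)(1+x^2)-\Big(m^2\alpha+\frac1{12}\Big)x+2\eps Kx\\
&-\frac{\gamma r}mx^2+mr\phi-\frac56mr_1 .
\end{aligned}
\end{equation}

We make one observation before distinguishing two cases. If $\alpha\ge1/2$ and $0\le\kappa\le1$, then $\mu\mapsto\mu^2\alpha x+\kappa x^2/\mu$ is increasing for $\mu\ge m$, because $x\le\sqrt2\,m$ and $m^2\ge2$. In an upper bound for $m^2\alpha x+\kappa x^2/m$ we may therefore replace $m$ by $\sqrt{7/2}$.

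\smallskip
\noindent\emph{Case 1: $\alpha\le8/9$.}
Since $2x\le M$, we have $x^2+2Kx\ge2x$. Also $\gamma r/m\le(1+\alpha)/(4m)+\alpha/4$. Writing $1+\alpha=2\alpha+\eps$ in the coefficient of $x^2$, we deduce from \eqref{eq:A2} that $F\ge\Phi_\alpha-\Lambda$, where
\begin{align*}
\Phi_\alpha&=\Big(\frac74\alpha-\frac{1+\alpha}{4m}\Big)x^2-\Big(m^2\alpha+\frac1{12}-2(1-\alpha)\Big)x+1+\alpha,\\
\Lambda&=\frac{m(1+\beta)}4\Big(\frac56-\phi\Big)_+ .
\end{align*}
The function $\Phi_\alpha$ is affine in $\alpha$. Clearly $\Phi_0\ge1$, and the observation above gives
\begin{align*}
\Phi_{1/2}&\ge0.67x^2-0.84x+1.5>1.2,\\
\Phi_{8/9}&\ge1.3x^2-2.98x+1.88>0.17 .
\end{align*}

If $\alpha\le1/2$, then $m(1+\beta)/4<1.1$, and so $\Lambda<1\le\Phi_\alpha$.

If $1/2\le\alpha\le8/9$, then $m(1+\beta)/4<1.3$. By \eqref{eq:Delta},
$$
\phi\ge\frac{2\gamma^3}{8-7\alpha}\ge\frac{3\alpha-1}{8-7\alpha}\ge2\alpha-\frac{16}{15}.
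$$
The last inequality is $210\alpha^2-307\alpha+113\ge0$, and this quadratic has negative discriminant. Hence $\Lambda\le1.3(1.9-2\alpha)$. This affine function equals $1.17$ at $\alpha=1/2$ and is less than $0.16$ at $\alpha=8/9$. So again $\Lambda<\Phi_\alpha$.

\smallskip
\noindent\emph{Case 2: $\alpha\ge8/9$.}
Now $\eps/\Delta\le1/2$, so $\phi\ge\gamma$, and \eqref{eq:A2} gives
$$
F\ge(1+\alpha)(1+x^2)-\Big(m^2\alpha+\frac1{12}\Big)x+r\Big[\sqrt2\Big(\sqrt\alpha-\frac56\Big)-\frac{x^2}m\Big].
$$
The right side is affine in $r\in[0,1]$. For $r=0$ it is positive because $1+x^2\ge2x$. For $r=1$ it is concave in $\alpha$. By the observation, its values at $\alpha=8/9$ and $\alpha=1$ are then at least
$$
1.35x^2-3.2x+2.04\qquad\text{and}\qquad 1.46x^2-3.59x+2.23 .
$$
Both quadratics have negative discriminant. Thus $F>0$ in the first sector.

\medskip
\noindent\textbf{Step 2: A common estimate for $yD\ge0$.}
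In the two remaining sectors $N=\sqrt J$. Put
$$
c=\frac xN\in[0,1],\qquad \sigma=1-c^2=\frac{yD}{2J},\qquad \tau=\frac{\beta xy}J .
$$
Then
\begin{equation}\label{eq:JW}
W=(1+\sigma)J,\qquad 2J\,yD=W^2-x^4\le W^2 .
\end{equation}
From $\dot J=xKD+\dot W/2$ and \eqref{eq:Wdot} we compute
$$
G=\frac{\beta^2}2(1+\sigma)+\Big(1+\frac\eps4\Big)\tau-\Gamma-\Big[\frac{\alpha\sigma}2+\Big(\frac2M-\frac\eps4\Big)\tau\Big]x^2,
$$
where
$$
\Gamma=(R-1)\frac{\beta x(2y-\beta x)}{2J}.
$$
Since $W\ge J$, we have $Nx^4/W^2\le c^2x$. Therefore
$$
2NK-\frac{Nx^4}{4MW^2}\ge\frac{c^2x(K-1)}{4M}=-\frac{c^2x^3}{4M^2}\ge-\frac{c^2x^2}{32}.
$$
Together with \eqref{eq:bounds} and \eqref{eq:b}, this yields
\begin{equation}\label{eq:common}
\begin{aligned}
F\ge{}&1+\alpha+\frac{\beta^2}2(1+\sigma)+Cx^2-\beta^2cx-\Gamma\\
&+\Big(1+\frac\eps4\Big)\tau-2\beta\eps T-\frac78\eps\,\frac{\sqrt{2J}\,|y|\,b}W,
\end{aligned}
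\end{equation}
with
$$
C=1+\alpha-\frac{\alpha\sigma}2-\frac{\eps c^2}{32}-\Big(\frac2M-\frac\eps4\Big)\tau .
$$
Note that $2/M-\eps/4>0$.

\medskip
\noindent\textbf{Step 3: The sector $y\ge\beta x$.}
Since $0\le\beta xD\le yD$, we have
$$
\beta^2c^2\le\tau\le\beta^2c^2+2\sigma .
$$
The upper bound gives a lower bound for $C-M/8$ which is affine in $c^2$. Its values at $c=1$ and $c=0$ are
$$
1-\frac M8-\frac\eps{32}+\frac{\eps\beta^2}4>0\qquad\text{and}\qquad \frac{(M-4)(8-M)}{8M}\ge0 .
$$
Hence $C\ge M/8=m^2/4$, and so
\begin{equation}\label{eq:B1}
Cx^2-\beta^2cx\ge-\alpha\beta^2c^2\ge-\alpha\tau .
\end{equation}

Next, $y^2=yD+\beta xy$ and \eqref{eq:JW} give $2Jy^2\le W^2(1+2\beta T)$. By \eqref{eq:b} and \eqref{eq:Delta},
$$
\frac{\sqrt{2J}\,y\,b}W\le\frac{1+2\beta T+b^2}2\le1+2\beta T-2\eps T^2 .
$$
We insert this and \eqref{eq:B1} in \eqref{eq:common}, and use $1+\eps/4-\alpha=5\eps/4$ and $\tau\ge\beta T$. The result is
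\begin{align*}
F+\Gamma&\ge\frac{1+15\alpha}8+\frac{\beta^2}2-\frac52\beta\eps T+\frac74(\eps T)^2\\
&\ge\frac{1+15\alpha}8-\frac{11}{28}\beta^2\ge\frac{1+4\alpha}8 .
\end{align*}

It remains to bound $\Gamma$. We have
$$
J=\Big(1-\frac{\beta^2}8\Big)x^2+\frac12\Big(y-\frac{\beta x}2\Big)^2\ge\sqrt{2-\frac{\beta^2}4}\;x\Big(y-\frac{\beta x}2\Big).
$$
Since $R-1\le1/3$, it follows that
$$
(\Gamma_+)^2\le\frac{\beta^2}{9(2-\beta^2/4)}\le\frac{28\alpha}{9(16-7\alpha)}<\Big(\frac{1+4\alpha}8\Big)^2 .
$$
The last inequality holds because $64\cdot28/9<200$ and
$$
(1+4\alpha)^2(16-7\alpha)-200\alpha=(1-\alpha)(16-63\alpha+112\alpha^2)+25\alpha^2>0 .
$$
Thus $F>0$ in the second sector.

\medskip
\noindent\textbf{Step 4: The sector $y\le0$.}
Here $yD=y^2+\beta x|y|$, $\tau\le0$ and $b\le1$. By \eqref{eq:JW}, the last term of \eqref{eq:common} is at least $-7\eps/8$. The bound $1-R\le|y|$ gives
$$
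\Gamma\le\frac{\beta x\,yD}J=2\beta x\sigma .
$$
Since $W\le2J$ and $|\tau|\le\beta c\sqrt{2\sigma}$, we have
$$
\Big(1+\frac\eps4\Big)\tau-2\beta\eps T\ge-\frac{1+3\alpha}4|\tau|\ge-\frac{\beta^2c^2}2-\frac{(1+3\alpha)^2}{16}\sigma .
$$
Moreover $C\ge(1+\alpha/2)\sigma+2\alpha c^2$. Completing two squares, we get
$$
Cx^2-2\beta x\sigma-\beta^2cx\ge-\frac{2\beta^2}{2+\alpha}\sigma-\frac{m^4}8\alpha .
$$
We insert these bounds in \eqref{eq:common} and use $2\le m^2\le7/2$. This gives
\begin{align*}
F&\ge\frac18+\frac{11}{32}\alpha+\Big(\frac{\alpha\beta^2}{2+\alpha}-\frac{(1+3\alpha)^2}{16}\Big)\sigma\\
&\ge\frac18+\frac{11}{32}\alpha-\frac{1+6\alpha}{16}=\frac{2-\alpha}{32}>0,
\end{align*}
where we used $\alpha\beta^2/(2+\alpha)\ge2\alpha^2/3\ge9\alpha^2/16$. This finishes the proof.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{prop:positive}]
By Lemma \ref{lem:start}, $P$ and $Q$ are smooth in $\eps$ up to $\beta=m$, with
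$$
P=P_1\eps+O(\eps^2),\qquad Q\to Q_0=\Big(x_0+\frac1{x_0}\Big)v|_{\beta=m}>0 .
$$
The terms of order $\eps$ in the first equation of \eqref{eq:PQdot} give
$$
(\nu+mK_0)P_1=\frac12x_0^2Q_0 .
$$
Hence $P_1>0$. Since $N\to x_0$, we also have
\begin{equation}\label{eq:limit}
\lim_{\beta\to m}\frac{\eps NQ}{\beta P}=\frac{2(\nu+mK_0)}{mx_0}>\frac{2(1+x_0^2)}{m^2x_0}\ge\frac4{m^2}>1 .
\end{equation}

\medskip
\noindent\textbf{Case 1: $M\ge4$.}
By \eqref{eq:limit}, the inequalities $P>0$ and $Q/P>\beta/(\eps N)$ hold for $s$ near $-\infty$. Suppose that one of them first fails at a time $s_1$ with $\beta(s_1)\ge0$. Since $Q>0$ before $s_1$, the first equation of \eqref{eq:PQdot} shows that $P(s_1)>0$. So $Q/P-\beta/(\eps N)$ vanishes at $s_1$, and its left derivative there is nonpositive. The left derivative of $N$ equals that of an expression attaining the maximum in its definition. We thus contradict \eqref{eq:touch} and Lemma \ref{lem:barrier}.

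\medskip
\noindent\textbf{Case 2: $M=3$.}
Here $p=q=2$, $\delta=0$, $x_0=1$ and $|y|<m$. While $\beta\ge0$, the function $\gamma|x|$ decreases whenever it exceeds $1$, since then $\beta|x|>|y|$. It tends to $1$ as $s\to-\infty$, and therefore $\gamma|x|\le1$.

From $(x^2-2y^2)(x^2-y^2)\ge-(3-2\sqrt2)x^2y^2$ we get
$$
\Sigma\ge K+\Big(\frac\eps2-\frac1{15}\Big)T^2 .
$$
This is positive if $\eps\ge1/3$. If $\eps\le1/3$, then $x^2\le3/2$, so $K\ge1/2$, while $|T|\le1/(2-\beta)<2$. Hence $\Sigma>0$ in both cases. The off-diagonal coefficients of the linear system \eqref{eq:PQdot} are thus nonnegative, so $P$ and $Q$ stay positive.
\end{proof}

\section{Classification of the Einstein metrics}\label{sec:class}

\subsection{The shooting curve}
On $\Omega$ we consider the energy and the angle
$$
E(x,y)=\int_0^x\frac{z\,dz}{K(z)}+\int_0^y\frac{z\,dz}{R(z)},\qquad (x,y)=\sqrt{x^2+y^2}\,(\sin\theta,\cos\theta).
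$$
The energy increases strictly along rays from the origin. So a point of $\Omega\setminus\{0\}$ is determined by $E$ and by $\theta$ modulo $2\pi$.

Along a regular trajectory we choose $\theta$ continuously, starting from the value $\theta_0=\arctan(1/m)\in(0,\pi/2)$. At a zero of $x$ we have $\dot\theta=1$. Hence $\theta$ crosses multiples of $\pi$ only upwards, and it stays positive.

Let $\zeta(a)\in\Omega\setminus\{0\}$ be the point where the regular trajectory meets $\{\beta=0\}$, and let $\theta(a)$ be its angle. Both are smooth in $a$. We write tangent vectors to $\Omega$ as $(Ku,Rv)$. Then \eqref{eq:PQ} with $\beta=0$ defines two one-forms $P,Q$ on $\Omega\setminus\{0\}$, and $P=dE$. Proposition \ref{prop:positive} states that
\begin{equation}\label{eq:spiral}
\frac d{da}E(\zeta(a))>0,\qquad Q\Big(\frac{d\zeta}{da}\Big)>0\qquad\text{for all }a>0 .
\end{equation}
The kernel of $dE$ is spanned by $Y=(Ky,-Rx)$, and
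\begin{equation}\label{eq:Y}
Q(Y)=-(1+x^2)<0,\qquad d\theta(Y)=\frac{Ky^2+Rx^2}{x^2+y^2}>0 .
\end{equation}

\subsection{Matching at the minimal orbit}
By Lemma \ref{lem:system}, a solution of either boundary value problem consists of two regular solutions, one from each end, whose data agree at $\beta=0$. Its nodal number is the number of zeros of $x$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1: The product $S^{p+1}\times S^q$.}
Reversing $t$ sends $(x,y,\beta)$ to $(-x,y,-\beta)$. So solutions correspond to pairs $(a,\tilde a)$ such that $\zeta(a)$ and $\zeta(\tilde a)$ are exchanged by $(x,y)\mapsto(-x,y)$. This reflection preserves $E$, and thus \eqref{eq:spiral} forces $\tilde a=a$. The matching condition becomes $\theta(a)=j\pi$ with an integer $j\ge1$, and the nodal number is then $2j-1$.

At such a point $x=0$, where $Q=-u/y=-d\theta$. Hence $d\theta/da<0$ whenever $\theta(a)=j\pi$. It follows that each value $j\pi$ is attained at most once.

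By (B2), infinitely many of these values are attained. The value $\pi$ is attained by the product metric. By the intermediate value theorem all of them are attained.

\medskip
\noindent\textbf{Step 2: The sphere $S^{n+1}$.}
From the end $t=\ell$ we apply the same construction with $p$ and $q$ exchanged, and mark the resulting objects with a tilde. By \eqref{eq:variables}, the two sets of coordinates are related by
$$
(\tilde x,\tilde y,\tilde\beta)=(x,-y,-\beta),\qquad \tilde R(\tilde y)=R(y).
$$
Thus $(\tilde u,\tilde v)=(u,-v)$, and at $\beta=0$ we have $\tilde E=E$ and $\tilde Q=-Q$. Let $\zeta^*(\tilde a)$ be the second shooting curve, written in the coordinates $(x,y)$. Its angle is $\pi-\tilde\theta(\tilde a)$ modulo $2\pi$, and \eqref{eq:spiral} becomes
$$
\frac d{d\tilde a}E(\zeta^*(\tilde a))>0,\qquad Q\Big(\frac{d\zeta^*}{d\tilde a}\Big)<0 .
$$

We can therefore parametrize both curves by $E$. Let $I$ be the open interval of energies attained on both, and let $\Theta=\theta+\tilde\theta>0$ on $I$. The solutions correspond exactly to the energies $E\in I$ with
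\begin{equation}\label{eq:match}
\Theta(E)=(k+1)\pi,\qquad k\ge0\text{ even}.
\end{equation}
Along such a solution the angle runs from $\theta_0$ to $(k+1)\pi-\theta_0$, so its nodal number is $k$.

At a solution of \eqref{eq:match}, the vector $\xi=d\zeta/dE-d\zeta^*/dE$ satisfies $dE(\xi)=0$ and $Q(\xi)>0$. By \eqref{eq:Y} it is a negative multiple of $Y$. Hence
$$
\frac{d\Theta}{dE}=d\theta(\xi)<0 .
$$
So \eqref{eq:match} has at most one solution for each even $k$. The round metric gives $k=0$, and by (B2) infinitely many $k$ occur. By the intermediate value theorem, every even $k$ occurs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:properties}]
(i) For odd $k$ we have shown that $\tilde a=a$. If $k$ is even and $p=q$, the energy is the same injective function of the parameter at both ends, so again $\tilde a=a$. The symmetries now follow from the uniqueness in (B1).

(ii) The functions $\theta(a)$ and $\Theta(E)$ cross each relevant level exactly once, and downwards. A higher level is therefore crossed at a smaller value of $a$, respectively of $E$. Since $E$ increases with $a$, we get $a_{k+2}<a_k$.

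(iii) Let $\eta$ be a smooth invariant solution of the linearized equation. Since $p,q\ge2$, it is a combination of $dt^2$, $g_{S^p}$ and $g_{S^q}$ with coefficients depending on $t$. The quantities in \eqref{eq:variables} are defined for every invariant metric, with derivatives taken in arc length. Let $H_1,x_1,y_1$ be the first variations of $H,x,y$ in the direction $\eta$.

Near $t=0$, the functions $tH_1$ and $t^2H'$ are smooth and even in $t$, and the second does not vanish. The same holds at $t=\ell$, and $H'<0$ in between. So $(H_1/H')\,\partial_t$ is a smooth vector field on the closed manifold. After subtracting from $\eta$ the Lie derivative of $g_k$ along this field, we may assume $H_1=0$.

Now $(x_1,y_1)$ solves the variational equation of \eqref{eq:system} at fixed $\beta$. It is bounded at both ends because $\eta$ is smooth. As $s\to-\infty$, the coefficient matrix of this equation converges exponentially to a matrix with eigenvalues $-mK_0<0<\nu$. So the solutions bounded at this end form a line, spanned by $\partial_a(x,y)$. The same argument applies at the other end.

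Thus at $\beta=0$ the vector $(x_1,y_1)$ is tangent to both shooting curves. But $Q/P$ is positive on the first tangent line and negative on the second, because both reflections in the proof of Theorem \ref{thm:main} preserve $P$ and reverse $Q$. Therefore $(x_1,y_1)$ vanishes at $\beta=0$, and hence identically. By Lemma \ref{lem:system} and \eqref{eq:three}, the point $(x,y,\beta)$ determines $f$, $h$ and the derivative of $H$ in arc length. We conclude that $\eta=0$.
\end{proof}

\section{Extension to other Einstein factors}\label{sec:ext}

On $S^{p+1}\times S^q$ the second factor never collapses. It may be replaced by any closed Einstein manifold $(X^q,g_X)$ with $\Ric(g_X)=(q-1)g_X$, without changing \eqref{eq:Einstein} or the boundary conditions. So, under \eqref{eq:range}, the Einstein metrics $dt^2+f^2g_{S^p}+h^2g_X$ on $S^{p+1}\times X$ with Einstein constant $n$ are classified in the same way. There is exactly one for each odd nodal number, and it is symmetric under $t\mapsto\ell-t$.

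The condition $n\le8$ enters through \eqref{eq:bounds} and \eqref{eq:Delta}. It is exactly the condition under which $W$ stays positive definite up to $\beta=m$. For $n=9$, Nienhaus--Wink \cite{NW} conjecture that each of the pairs $(2,7)$, $(3,6)$, $(4,5)$ gives exactly one non-round metric on $S^{10}$. In that case $W$ degenerates at $\beta=m$, and our argument does not decide the conjecture.

\begin{thebibliography}{99}

\bibitem{Bohm} C.~B\"ohm, \emph{Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces}, Invent. Math., 134 (1998), pp.~145--176.

\bibitem{BH} T.~Buttsworth and L.~Hodgkinson, \emph{Computationally-assisted proof of a novel $O(3)\times O(10)$-invariant Einstein metric on $S^{12}$}, arXiv:2412.01184.

\bibitem{Chi} H.~Chi, \emph{Positive Einstein metrics with $S^{4m+3}$ as the principal orbit}, Compos. Math., 160 (2024).

\bibitem{Coffman} C.~V. Coffman, \emph{Uniqueness of the ground state solution for $\Delta u-u+u^3=0$ and a variational characterization of other solutions}, Arch. Rational Mech. Anal., 46 (1972), pp.~81--95.

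\bibitem{FH} L.~Foscolo and M.~Haskins, \emph{New $G_2$-holonomy cones and exotic nearly K\"ahler structures on $S^6$ and $S^3\times S^3$}, Ann. of Math., 185 (2017), pp.~59--130.

\bibitem{GHP} G.~W. Gibbons, S.~A. Hartnoll and C.~N. Pope, \emph{Bohm and Einstein--Sasaki metrics, black holes and cosmological event horizons}, Phys. Rev. D, 67 (2003), 084024.

\bibitem{Huang} Y.~Huang, \emph{An $SO(3)\times SO(8)$-invariant Einstein metric on $S^3\times S^7$}, arXiv:2606.08888.

\bibitem{Kwong} M.~K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$}, Arch. Rational Mech. Anal., 105 (1989), pp.~243--266.

\bibitem{NW} J.~Nienhaus and M.~Wink, \emph{Einstein metrics on the ten-sphere}, arXiv:2303.04832.

\bibitem{Tang} M.~Tang, \emph{Uniqueness of bound states to $\Delta u-u+|u|^{p-1}u=0$ in $\mathbb R^n$, $n\ge3$}, arXiv:2409.06915.

\bibitem{Verger} G.~Verger, \emph{Instability of B\"ohm's Einstein metrics}, arXiv:2608.25865.

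\bibitem{Wang} Q.~S. Wang, \emph{Doubly warped product Einstein metrics on spheres}, arXiv:2606.05519.

\bibitem{Ziller} W.~Ziller, \emph{Homogeneous Einstein metrics on spheres and projective spaces}, Math. Ann., 259 (1982), pp.~351--358.

\end{thebibliography}

\end{document}
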